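\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Communication, Connectivity, and Randomness in Graph Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In distributed graph sketching, each of the $n$ vertices of a graph knows only its own neighbors and sends one message to a referee, who must then answer a question about the whole graph. With shared randomness, messages of $O(\log^3 n)$ bits suffice to decide connectivity. Whether deterministic protocols can also decide connectivity with short messages is a question that goes back to the introduction of the model in 2011. To our knowledge, the best lower bound was $\Omega(\log^3 n)$, inherited from the randomized case.

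We show that they cannot: every deterministic one-round protocol for connectivity needs messages of $\Omega(\sqrt{n})$ bits. This remains true under the promise that the graph is either disconnected or $\Omega(n)$-vertex-connected. The same bound holds for finding a spanning forest and for deciding bipartiteness.

For sparse graphs, our bound is tight. On graphs of degeneracy at most $d$, where $2 \le d \le n^{1/2-\epsilon}$, the optimal message length for connectivity is $\Theta(d \log n)$, the same order as for reconstructing the entire graph.

The proof starts from a message-counting argument that Kempe used for deterministic voting rules with short ballots.
\end{abstract}

\section{Introduction} \label{sec:introduction}

A network consists of $n$ vertices with distinct names. Each vertex knows the names of its neighbors and nothing else about the network. A \emph{referee}, who initially knows no edges, would like to learn whether the network is connected. To this end, all vertices simultaneously send one message each to the referee. This model was introduced by Becker et al.~\cite{BMNRST}, and is now usually called \emph{distributed graph sketching}. Messages of $n$ bits are enough for any task, since each vertex can describe its whole neighborhood. The question is how much shorter they can be.

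At first sight, connectivity seems to require long messages. A single edge may hold the graph together, and its endpoints have no way to recognize it among their other edges. Ahn, Guha, and McGregor~\cite{AGM} showed that this intuition is wrong. If the vertices share random bits, they can compute sketches of $O(\log^3 n)$ bits such that, when the sketches of any vertex set are added up, the edges inside the set cancel and an edge leaving it can be recovered.

Their protocol may err, and its guarantee requires a graph chosen independently of the shared random bits. One would therefore like a protocol that has (1) short messages, (2) a single round, and (3) no randomness. Dropping any one requirement makes the problem solvable:
\begin{itemize}
\item The sketches of \cite{AGM} have properties (1) and (2).
\item Bor\r{u}vka's algorithm, in which the referee announces the current components after each of $O(\log n)$ rounds, has properties (1) and (3).
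\item Sending whole neighborhoods has properties (2) and (3).
\end{itemize}
Becker et al.~\cite{BMNRST} asked whether all three can be had with $O(\log n)$ bits. Yu~\cite{Yu} excluded this by proving a lower bound of $\Omega(\log^3 n)$ even for randomized protocols. The central question remained: is there a deterministic protocol with polylogarithmic messages, or is randomness essential? We show that it is essential.

\subsection{Our Model and Results}

We place no restriction on a protocol other than the length of its messages. Different vertices may use different encodings, the encodings need not be linear, and all computation is free. (Definitions are given in Section~\ref{sec:preliminaries}.) Our main result is proved in Section~\ref{sec:general}.

\begin{theorem} \label{thm:main-intro}
Every deterministic one-round protocol that decides connectivity of $n$-vertex graphs with $b$-bit messages has $b > \sqrt{n}/144$. For $n \ge 160$, this holds even if the input is promised to be either disconnected or $\lfloor n/160 \rfloor$-vertex-connected.
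\end{theorem}

The bound applies equally to finding a spanning forest, since a spanning forest reveals whether the graph is connected. Because of the promise, it also applies to deciding $\kappa$-edge-connectivity or $\kappa$-vertex-connectivity for every $1 \le \kappa \le n/160$, and to approximating the minimum cut within any factor. Giving different vertices different message lengths does not help: the lengths must add up to $\Omega(n^{3/2})$ (Corollary~\ref{cor:total}).

Theorem~\ref{thm:main-intro} gives an exponential separation between deterministic and randomized protocols. It does not determine the deterministic complexity on general graphs, for which the best upper bound we know is $O(n)$. For sparse graphs, we do obtain the exact order. Graphs of degeneracy at most $d$ can be reconstructed from messages of $O(d \log n)$ bits~\cite{BMNRST,MT}. In Section~\ref{sec:sparse}, we show that merely deciding connectivity is no cheaper.

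\begin{theorem} \label{thm:sparse-intro}
Fix $\epsilon > 0$, and let $2 \le d \le n^{1/2-\epsilon}$. The optimal message length of a deterministic one-round protocol for connectivity on graphs of degeneracy at most $d$ is $\Theta(d \log n)$. The constant in the lower bound depends only on $\epsilon$.
\end{theorem}

Bipartiteness is another problem with randomized sketches of polylogarithmic length~\cite{AGM}. Section~\ref{sec:bipartite} shows that these cannot be derandomized either.

\begin{theorem} \label{thm:bipartite-intro}
Every deterministic one-round protocol that decides bipartiteness of $n$-vertex graphs with $b$-bit messages has $b > \sqrt{n}/144$.
\end{theorem}

\subsubsection*{From Ballots to Neighborhoods}

Our starting point is Kempe's lower bound for deterministic voting rules in which each voter sends $b$ bits about a ranking~\cite{Kempe}. His argument rests on a dichotomy. If sufficiently many messages rule out that some candidate is ranked last, then the adversary fixes that candidate in last place, and the number of usable messages shrinks by a definite factor. There are only $2^b$ messages, so this cannot happen too often. When it does not happen, the messages are ambiguous about every candidate, and the adversary exploits the ambiguity.

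We apply the same accounting to neighborhoods. If the message of a vertex $u$ always reveals whether $v$ is a neighbor, then fixing the status of $v$ suitably halves the number of usable messages. Hence, within any set of potential neighbors, at most $b$ are revealed in this way. It follows that for a random set $Y$ of $8b$ vertices and a random further vertex $v$, the edge $uv$ can usually be switched on without changing the message of $u$, provided that we also adjust the edges between $u$ and $Y$.

In voting, each ranking belongs to one voter and can be changed in isolation. In a graph, the adjustments are visible to the vertices of $Y$. We deal with this by letting $\Theta(n)$ vertices share just four such sets, which we call \emph{hubs}. Together, the hubs send only $O(b^2)$ bits. We also attach the two endpoints of a hidden edge to different hubs. A hub may then know which hidden edges are present, but it cannot see whether they join two components. What remains is a communication problem with only two senders, for which we prove a linear lower bound in Section~\ref{sec:two}. Thus $b^2 = \Omega(n)$.

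\subsection{Related Work}

Becker et al.~\cite{BMNRST} showed that graphs of bounded degeneracy can be reconstructed from $O(\log n)$-bit messages, while triangles and four-cycles cannot be detected with such messages. Montealegre and Todinca~\cite{MT} gave the bound $O(d \log n)$ for degeneracy $d$. They also showed that connectivity can be decided deterministically in $O(1/\epsilon)$ broadcast rounds with $O(n^{\epsilon} \log n)$ bits per message. Together with their result, Theorem~\ref{thm:main-intro} separates one round from a constant number of rounds by a polynomial factor.

With shared randomness, the $O(\log^3 n)$ bound of \cite{AGM} is optimal. This was proved for spanning forests by Nelson and Yu~\cite{NY}, and for connectivity by Yu~\cite{Yu}. With private randomness only, Holm et al.~\cite{HKTZZ} gave a protocol with $O(\sqrt{n} \log n)$ bits. Polynomial lower bounds are known for some problems that stay hard with shared randomness, such as maximal matching and maximal independent set~\cite{AKO}. An argument that applies to such protocols cannot give a polynomial bound for connectivity. Accordingly, our hard graphs depend on the protocol.

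The closest earlier work is that of Robinson and Tan~\cite{RT}. They proved that deterministic protocols for $\kappa$-edge-connectivity need $\Omega(\kappa)$ bits, for super-constant $\kappa = O(\sqrt{n})$. Our proof shares its outline with theirs: they too use pairs of neighborhoods with equal messages, attach many vertices to a small common set, and reduce from a simultaneous problem with two senders and a referee who has an input. Their bound does not cover ordinary connectivity, the case $\kappa = 1$. Theorem~\ref{thm:main-intro} gives $\Omega(\sqrt{n})$ in that case, as well as throughout their range.

The problem in Section~\ref{sec:two} belongs to the simultaneous-message version of the number-on-the-forehead model, studied by Babai et al.~\cite{BGKL}. We need no results about that model, and give a direct collision argument.

\section{Preliminaries} \label{sec:preliminaries}

\subsection{Graphs}

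All graphs are simple and undirected. The input graph has vertex set $[n] = \{1, \ldots, n\}$, and $N_G(v)$ denotes the set of neighbors of $v$ in $G$. A graph is \emph{$\lambda$-vertex-connected} if it has more than $\lambda$ vertices and stays connected whenever fewer than $\lambda$ vertices are deleted. Such a graph is also $\lambda$-edge-connected. A graph has \emph{degeneracy} at most $d$ if every non-empty induced subgraph has a vertex of degree at most $d$. Logarithms are to base 2.

\subsection{Communication-Bounded Protocols}

\begin{definition} \label{def:protocol}
A \emph{deterministic one-round protocol} consists of an encoding function $\mu_v$ for each vertex $v$, defined on the subsets of $[n] \setminus \{v\}$, and a decision function for the referee. The \emph{transcript} of a graph $G$ is the vector $(\mu_v(N_G(v)))_{v \in [n]}$. The output is the value of the decision function on the transcript. Vertex $v$ is \emph{$b$-bounded} if $\mu_v$ takes at most $2^b$ values. The protocol \emph{has $b$-bit messages} if all vertices are $b$-bounded.
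\end{definition}

From now on, all protocols are of this kind, and $b$ is a positive integer. The referee knows who sent each message. To show that a protocol is incorrect, it suffices to find two graphs with the same transcript and different correct answers.

\subsection{Tail Bounds}

We use two standard consequences of the Chernoff--Hoeffding bounds. If $\mathrm{Bin}(r,p)$ is a binomial random variable with $r$ trials and success probability $p$, then
\begin{equation} \label{eq:tails}
\Pr[\mathrm{Bin}(r, 1/4) < r/8] \le \exp(-r/32),
\qquad
\Pr[\mathrm{Bin}(r, 1/2) < r/4] \le \exp(-r/8).
\end{equation}

\section{A Lower Bound for Two Senders} \label{sec:two}

We begin with a simpler problem, to which the general one will be reduced. There are $t$ potential edges, indexed by $[t]$, and the set $P \subseteq [t]$ specifies those that are present. Each endpoint lies on one of two \emph{sides}. The vectors $\sigma, \tau \in \{1,2\}^t$ give the sides of the first and second endpoints, respectively. We call an index $i$ \emph{crossing} if $\sigma_i \ne \tau_i$.

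One sender sees $(\sigma, P)$ and sends $\alpha(\sigma, P)$. The other sees $(\tau, P)$ and sends $\beta(\tau, P)$. The referee knows $\sigma$ and $\tau$, and must decide whether $P$ contains a crossing index. The following lemma shows that this takes $\Omega(t)$ bits.

\begin{lemma} \label{lem:two}
Let $L \ge 1$ and $t \ge 128L$. Let $\alpha$ and $\beta$ be functions on $\{1,2\}^t \times 2^{[t]}$ such that the product of the sizes of their ranges is at most $2^L$. Then there are $\sigma, \tau \in \{1,2\}^t$ and $P, P' \subseteq [t]$ such that
\begin{enumerate}
\item $\alpha(\sigma, P) = \alpha(\sigma, P')$ and $\beta(\tau, P) = \beta(\tau, P')$,
\item $P$ contains no crossing index, and
\item $P'$ contains at least $t/32$ crossing indices.
\end{enumerate}
\end{lemma}

\begin{proof}
We first give both senders the same vector. For $P, P' \subseteq [t]$, define
\[
\Sigma(P, P') = \bigl\{ \rho \in \{1,2\}^t :
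\alpha(\rho, P) = \alpha(\rho, P') \text{ and } \beta(\rho, P) = \beta(\rho, P') \bigr\}.
\]
Draw $\rho, P, P'$ independently and uniformly. For each fixed $\rho$, the pair $(\alpha(\rho, P), \beta(\rho, P))$ takes at most $2^L$ values. By the Cauchy--Schwarz inequality, two independent copies of it agree with probability at least $2^{-L}$. Hence
\[
\Pr[\rho \in \Sigma(P, P')] \ge 2^{-L}.
\]

The size of $P' \setminus P$ is distributed as $\mathrm{Bin}(t, 1/4)$. By \eqref{eq:tails}, it is smaller than $t/8$ with probability at most $\exp(-t/32) \le \exp(-4L) < 2^{-L-1}$. So with probability at least $2^{-L-1}$, we have both $\rho \in \Sigma(P, P')$ and $|P' \setminus P| \ge t/8$. By averaging, we can fix $P$ and $P'$ such that $D := P' \setminus P$ has at least $t/8$ elements and $|\Sigma(P, P')| \ge 2^{t-L-1}$.

Group the vectors in $\Sigma(P, P')$ by their entries outside $D$. There are at most $2^{t-|D|}$ groups, so some group $\Sigma'$ has at least $2^{|D|-L-1}$ members. Pick any $\sigma \in \Sigma'$. By \eqref{eq:tails}, the number of vectors that agree with $\sigma$ outside $D$ and differ from it in fewer than $|D|/4$ entries is at most
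\[
2^{|D|} \exp(-|D|/8) \;\le\; 2^{|D|} \exp(-2L) \;<\; 2^{|D|-L-1}.
\]
Therefore some $\tau \in \Sigma'$ differs from $\sigma$ in at least $|D|/4 \ge t/32$ entries.

Both $\sigma$ and $\tau$ belong to $\Sigma(P, P')$, which gives the first claim. All crossing indices lie in $D = P' \setminus P$, which gives the other two.
\end{proof}

\section{The General Lower Bound} \label{sec:general}

We now turn to protocols in which all $n$ vertices send messages. We first show that an edge can be hidden from the messages of its endpoints. We then use this to embed the problem of Section~\ref{sec:two} into an arbitrary protocol.

Throughout, an integer $k \ge 1$ limits the number of edges used for hiding. It matters only for sparse graphs; for the main theorem, we will take $k = n$. Let $h(b,k)$ be the largest integer $h$ with
\[
\sum_{j=0}^{k} \binom{h}{j} \le 2^b.
\]
We have $h(b,k) \ge 1$, and
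\begin{equation} \label{eq:h}
h(b,k) = b \ \text{ if } k > b,
\qquad\qquad
h(b,k) \le k \cdot 2^{b/k} \ \text{ for all } k.
\end{equation}
The first statement holds because the sum equals $2^h$ whenever $h \le k$. The second is trivial if $h(b,k) < k$, and otherwise follows from $(h/k)^k \le \binom{h}{k} \le 2^b$.

\begin{lemma} \label{lem:exposed}
Let $g$ be a function on the subsets of a finite set $W$, taking at most $2^b$ values. Call $w \in W$ \emph{exposed} if $g(S) \ne g(S')$ for all sets $S, S' \subseteq W$ of size at most $k$ with $w \notin S$ and $w \in S'$. Then at most $h(b,k)$ elements of $W$ are exposed.
\end{lemma}

\begin{proof}
Let $E$ be the set of exposed elements. Any two distinct subsets of $E$ of size at most $k$ disagree on an exposed element, so $g$ gives them different values. Thus $\sum_{j=0}^{k} \binom{|E|}{j} \le 2^b$.
\end{proof}

For $k = n$, the proof says that each exposed element accounts for a factor of two in the number of messages. This is our counterpart of the factor lost with each sacrificed candidate in~\cite{Kempe}.

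Next, we describe the graphs used in all of our lower bounds.

\begin{definition} \label{def:layout}
A \emph{layout} with positive integer parameters $(t, z, \lambda, k)$ assigns the following roles to distinct vertices:
\begin{itemize}
\item $2t$ \emph{terminals} $u_1, v_1, \ldots, u_t, v_t$;
\item four \emph{anchor sets} $A_1, A_2, B_1, B_2$, each with $\lambda$ vertices;
\item four \emph{hubs} $Y_1, Y_2, Z_1, Z_2$, each with $z$ vertices.
\end{itemize}
The set of all remaining vertices is denoted by $R$. For each $i \in [t]$, $s \in \{1,2\}$ and $p \in \{0,1\}$, the layout also specifies \emph{masks} $Y_{i,s,p} \subseteq Y_s$ and $Z_{i,s,p} \subseteq Z_s$, each of size at most $k - p$.

A \emph{frame} $F$ is any graph on the non-terminal vertices. Given $F$, vectors $\sigma, \tau \in \{1,2\}^t$ and a set $P \subseteq [t]$, put $p_i = 1$ if $i \in P$ and $p_i = 0$ otherwise. The graph $G_F(\sigma, \tau, P)$ consists of the edges of $F$ and, for each $i \in [t]$,
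\begin{itemize}
\item all edges between $u_i$ and $A_{\sigma_i} \cup Y_{i,\sigma_i,p_i}$;
\item all edges between $v_i$ and $B_{\tau_i} \cup Z_{i,\tau_i,p_i}$;
\item the edge $u_i v_i$, if $i \in P$.
\end{itemize}
\end{definition}

The anchors tie each terminal to its side even when its mask is empty. The masks serve to conceal the edge $u_i v_i$. We call a layout \emph{concealing} for a protocol if, for all $i \in [t]$ and $s \in \{1,2\}$,
\begin{align}
\mu_{u_i}(A_s \cup Y_{i,s,0}) &= \mu_{u_i}(A_s \cup Y_{i,s,1} \cup \{v_i\}), \label{eq:conceal-u} \\
\mu_{v_i}(B_s \cup Z_{i,s,0}) &= \mu_{v_i}(B_s \cup Z_{i,s,1} \cup \{u_i\}). \label{eq:conceal-v}
\end{align}

\begin{lemma} \label{lem:layout}
Fix a protocol, and let $Q$ be a set of $b$-bounded vertices. Let $z = 8h(b,k)$, and suppose that $|Q| \ge 4t + 4z + 4\lambda$. Then there is a concealing layout with parameters $(t, z, \lambda, k)$ whose terminals, anchors and hubs all lie in $Q$.
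\end{lemma}

\begin{proof}
Order $Q$ uniformly at random. Use consecutive blocks of this order as the four anchor sets, the four hubs, and $2t$ pairs $(u_i, v_i)$. These are twice as many pairs as we need. Call $i \in [2t]$ \emph{good} if masks of the permitted sizes can be chosen so that \eqref{eq:conceal-u} and \eqref{eq:conceal-v} hold for both values of $s$. These four requirements involve different masks, so they can be met separately.

Fix $i$ and $s$, and consider \eqref{eq:conceal-u}. Condition on the vertex $u_i$, the set $A_s$, and the set $W = Y_s \cup \{v_i\}$. This determines the function
\[
g(S) = \mu_{u_i}(A_s \cup S), \qquad S \subseteq W,
\]
which takes at most $2^b$ values. Under this conditioning, $v_i$ is uniformly distributed over the $z+1$ elements of $W$. By Lemma~\ref{lem:exposed}, it is exposed for $g$ with probability at most $h(b,k)/(z+1) < 1/8$.

If $v_i$ is not exposed, then there are $S, S' \subseteq W$ of size at most $k$ with $v_i \notin S$, $v_i \in S'$ and $g(S) = g(S')$. The masks $Y_{i,s,0} = S$ and $Y_{i,s,1} = S' \setminus \{v_i\}$ are subsets of $Y_s$, have the permitted sizes, and satisfy \eqref{eq:conceal-u}.

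The same argument applies to \eqref{eq:conceal-v}, conditioning instead on $v_i$, $B_s$ and $Z_s \cup \{u_i\}$. By a union bound over the four requirements, each index is good with probability more than $1/2$. Hence some order of $Q$ has at least $t$ good indices. Keep $t$ of the good pairs as terminals, and put the other pairs into $R$.
\end{proof}

Combining Lemmas~\ref{lem:two} and~\ref{lem:layout} gives the statement from which all of our lower bounds follow.

\begin{proposition} \label{prop:fooling}
Fix a protocol with at least $m$ vertices that are $b$-bounded, where
\[
m \ge 20480 \cdot b \cdot h(b,k).
\]
Let $\lambda$ be an integer with $1 \le \lambda \le m/160$. Then there is a layout with these values of $\lambda$ and $k$ that has the following property. For every frame $F$, there are $\sigma, \tau, P, P'$ such that
\begin{enumerate}
\item $G_F(\sigma, \tau, P)$ and $G_F(\sigma, \tau, P')$ have the same transcript,
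\item $P$ contains no crossing index, and
\item $P'$ contains at least $\lambda$ crossing indices.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $h = h(b,k)$, and set $t = \lfloor m/5 \rfloor$, $z = 8h$ and $L = 4zb = 32bh$. The hypotheses give $t \ge 4096bh = 128L$ and $t \ge 32\lambda$. In particular, $4z + 4\lambda \le t$, so $4t + 4z + 4\lambda \le m$. By Lemma~\ref{lem:layout}, there is a concealing layout with parameters $(t, z, \lambda, k)$ whose hub vertices are all $b$-bounded.

Fix a frame $F$. The messages sent in $G_F(\sigma, \tau, P)$ fall into four groups.
\begin{itemize}
\item The neighborhood of an anchor or a vertex of $R$ does not depend on $P$. Neither, therefore, does its message.
\item By \eqref{eq:conceal-u} and \eqref{eq:conceal-v}, the message of a terminal does not depend on $P$.
\item A vertex $y \in Y_s$ is adjacent to its neighbors in $F$, and to those $u_i$ with $\sigma_i = s$ and $y \in Y_{i,s,p_i}$. Its neighborhood thus depends only on $(\sigma, P)$. Let $\alpha(\sigma, P)$ be the list of messages sent by $Y_1 \cup Y_2$.
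\item Likewise, the list of messages sent by $Z_1 \cup Z_2$ is a function $\beta(\tau, P)$.
\end{itemize}
Each of $\alpha$ and $\beta$ takes at most $2^{2zb}$ values, so the product of the sizes of their ranges is at most $2^L$. Let $\sigma, \tau, P, P'$ be given by Lemma~\ref{lem:two}. Replacing $P$ by $P'$ leaves all four groups of messages unchanged. The set $P$ contains no crossing index, and $P'$ contains at least $t/32 \ge \lambda$ of them.
\end{proof}

We can now prove Theorem~\ref{thm:main-intro}. It is trivial for $n < 160$, so we restate it for the remaining range.

\begin{theorem} \label{thm:main}
Let $n \ge 160$ and $b \le \sqrt{n}/144$. For every protocol with $b$-bit messages, some disconnected graph has the same transcript as some $\lfloor n/160 \rfloor$-vertex-connected graph.
\end{theorem}

\begin{proof}
Set $m = k = n$ and $\lambda = \lfloor n/160 \rfloor$. By \eqref{eq:h}, we have $h(b,k) = b$. Since $144^2 > 20480$, Proposition~\ref{prop:fooling} applies. For the layout it provides, split the non-terminal vertices into
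\begin{equation} \label{eq:sides}
K_1 = A_1 \cup B_1 \cup Y_1 \cup Z_1 \cup R,
\qquad
K_2 = A_2 \cup B_2 \cup Y_2 \cup Z_2.
\end{equation}
Let the frame $F$ consist of a clique on $K_1$ and a clique on $K_2$. We obtain graphs $G = G_F(\sigma, \tau, P)$ and $G' = G_F(\sigma, \tau, P')$ with the same transcript.

For $s \in \{1,2\}$, let
\[
V_s = K_s \cup \{u_i : \sigma_i = s\} \cup \{v_i : \tau_i = s\}.
\]
These two non-empty sets partition $[n]$. In either graph, the only possible edges between them are the edges $u_i v_i$ with $i$ crossing. Since $P$ contains no crossing index, $G$ is disconnected.

Now delete fewer than $\lambda$ vertices from $G'$. Each terminal in $V_s$ has $\lambda$ anchors as neighbors in the clique $K_s$, and at least one of them survives. So what remains of $V_s$ is connected, for both values of $s$. The edges between $V_1$ and $V_2$ form a matching of size at least $\lambda$, so one of them survives as well. Hence the remaining graph is connected, and $G'$ is $\lambda$-vertex-connected.
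\end{proof}

Proposition~\ref{prop:fooling} limits only $m$ of the vertices. This lets us treat unequal message lengths.

\begin{corollary} \label{cor:total}
If a protocol decides connectivity, and each vertex $v$ is $b_v$-bounded, then $\sum_v b_v = \Omega(n^{3/2})$.
\end{corollary}

\begin{proof}
Let $b = \lceil \frac{2}{n} \sum_v b_v \rceil$. At least $n/2$ vertices are $b$-bounded. Suppose that $n/2 \ge 20480b^2$. Apply Proposition~\ref{prop:fooling} with $m = \lceil n/2 \rceil$, $k = n$ and $\lambda = 1$, using the frame from the preceding proof. This gives a disconnected graph and a connected graph with the same transcript, a contradiction. Hence $b > \sqrt{n/40960}$, and $\sum_v b_v > n(b-1)/2 = \Omega(n^{3/2})$.
\end{proof}

\section{A Tight Bound for Sparse Graphs} \label{sec:sparse}

In this section, we prove Theorem~\ref{thm:sparse-intro}. For the lower bound, we keep the masks small and replace the cliques by paths.

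\begin{theorem} \label{thm:sparse}
Let $d \ge 2$. If a protocol with $b$-bit messages decides connectivity on all graphs of degeneracy at most $d$, then
\[
b > \frac{d-1}{2} \cdot \log \frac{n}{20480\, d^2}.
\]
\end{theorem}

\begin{proof}
Set $k = d-1$, and suppose that $n \ge 20480 \cdot b \cdot h(b,k)$. Apply Proposition~\ref{prop:fooling} with $m = n$ and $\lambda = 1$. Let the frame consist of a path through all of $K_1$ and a path through all of $K_2$, with $K_1, K_2$ as in \eqref{eq:sides}. In both resulting graphs, each of the sets $V_1, V_2$ from the proof of Theorem~\ref{thm:main} is connected. One graph has an edge between $V_1$ and $V_2$, and the other has none. So exactly one of them is connected.

Both graphs have degeneracy at most $d$. Indeed, the terminals of pair $i$ have degree at most $1 + (k - p_i) + p_i = d$, and an induced subgraph without terminals is a forest. Since the two graphs have the same transcript, the protocol is incorrect, a contradiction.

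We conclude that $n < 20480 \cdot b \cdot h(b,k)$. Write $x = b/k$. By \eqref{eq:h} and the inequality $x \le 2^x$,
\[
n \;<\; 20480\, k^2 \cdot x\, 2^x \;\le\; 20480\, d^2 \cdot 4^x.
\]
Taking logarithms and multiplying by $k/2$ completes the proof.
\end{proof}

For $2 \le d \le n^{1/2-\epsilon}$, this bound is $\Omega(d \log n)$. The matching upper bound is known; we recall its short proof.

\begin{proposition}[\cite{BMNRST,MT}] \label{prop:upper}
For $1 \le d < n$, there is a protocol with $O(d \log n)$-bit messages from which the referee can reconstruct every graph of degeneracy at most $d$.
\end{proposition}

\begin{proof}
Fix a prime $q$ with $n < q \le 2n$. Each vertex $v$ sends its degree, along with the power sums $\sum_{w \in N_G(v)} w^j \bmod q$ for $j = 1, \ldots, d$.

The referee picks a vertex $v$ of degree at most $d$. Because $d < q$, Newton's identities determine the polynomial $\prod_{w \in N_G(v)} (X - w)$ over $\mathbb{F}_q$ from its message, and hence determine $N_G(v)$. The referee records the edges at $v$, and subtracts the contribution of $v$ from the degrees and power sums of its neighbors. The result is the list of messages for $G - v$, which again has degeneracy at most $d$. Repeating this step recovers all edges.
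\end{proof}

Theorem~\ref{thm:sparse} and Proposition~\ref{prop:upper} together prove Theorem~\ref{thm:sparse-intro}.

\section{A Lower Bound for Bipartiteness} \label{sec:bipartite}

For bipartiteness, we choose a frame in which a crossing edge creates an odd cycle.

\begin{proof}[Proof of Theorem~\ref{thm:bipartite-intro}]
Suppose that $b \le \sqrt{n}/144$, and apply Proposition~\ref{prop:fooling} with $m = k = n$ and $\lambda = 1$. Color
\[
A_1 \cup Y_1 \cup B_2 \cup Z_2 \cup R \ \text{ red},
\qquad
A_2 \cup Y_2 \cup B_1 \cup Z_1 \ \text{ blue}.
\]
Let the frame $F$ be the complete bipartite graph between the two color classes. It is connected, so this is its only proper two-coloring, up to exchanging the colors.

Consider $G_F(\sigma, \tau, P)$ for arbitrary $\sigma, \tau, P$. Each terminal has at least one neighbor in the frame, and all of these neighbors have the same color. Its own color is therefore forced: $u_i$ must be blue exactly when $\sigma_i = 1$, and $v_i$ must be red exactly when $\tau_i = 1$. This colors all edges properly, except possibly the edges $u_i v_i$. The endpoints of $u_i v_i$ have different colors if and only if $\sigma_i = \tau_i$.

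Thus $G_F(\sigma, \tau, P)$ is bipartite if and only if $P$ contains no crossing index. Of the two graphs with equal transcripts given by Proposition~\ref{prop:fooling}, exactly one is bipartite, so the protocol is incorrect.
\end{proof}

\section{Conclusions} \label{sec:conclusions}

We have shown that the polylogarithmic sketches for connectivity, spanning forests and bipartiteness have no deterministic counterparts. On general graphs, a gap remains between our lower bound of $\Omega(\sqrt{n})$ and the trivial upper bound of $O(n)$. Our argument stops at $\sqrt{n}$ because it lets the $\Theta(b)$ vertices of a hub pool their knowledge. Once $b^2$ is much larger than $n$, the two senders of Section~\ref{sec:two} can simply transmit $P$. A stronger bound along these lines would have to use the fact that each hub vertex sees only its own edges.

A second question concerns private randomness. The protocol of Holm et al.~\cite{HKTZZ} uses $O(\sqrt{n} \log n)$ bits, which is close to our bound, but our proof does not apply to such protocols. Lemma~\ref{lem:exposed} produces neighborhoods with exactly equal messages, whereas a vertex that reports a random neighbor has a different message distribution for every neighborhood.

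Finally, we have considered only a single round. With two rounds, a vertex can adapt its second message to what the referee learned from the first, and the masks can no longer be chosen one vertex at a time. It would be interesting to know whether every deterministic protocol with a constant number of rounds needs messages of polynomial length, as the protocols of \cite{MT} do.

\end{document}
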